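\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{con}[equation]{Construction}
\newtheorem{eg}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\sk}{sk}
\newcommand{\mU}{{\mathbb U}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\Ogl}{{\mathbf O}_{\mathrm{gl}}}
\newcommand{\Oinj}{{\mathbf O}_{\mathrm{inj}}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\dq}{/\!\!/}
\renewcommand{\to}{\longrightarrow}

\title{Finite group actions and orbispaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55P91, 57R18, 57R85, 19D06}
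\keywords{orbispace, orbifold, plus construction, cobordism}

\begin{document}

\begin{abstract}
An orbifold is locally a quotient by a finite group.
In general it is not such a quotient globally, not even up to homotopy.
We show that homology cannot see the difference.
For every compact orbifold $X$, and more generally for every finite complex of finite groups
in the sense of Haefliger, there are a finite group $G$, a finite $G$-CW-complex $M$
and a map $M\dq G\to X$ that is acyclic on all fixed point spaces.
The group $G$ depends only on the dimension of $X$ and on the size of its isotropy groups.
Moreover, every closed orbifold is cobordant to the quotient of a closed manifold by a
finite group, and orbifold cobordism is the colimit of equivariant cobordism over all finite groups.

Behind these results is the fact that the universal orbispace is the plus construction
of the classifying space of Hall's universal locally finite group;
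in particular, it is three-dimensional.
Pardon's theorem that orbispaces have enough vector bundles is a short corollary.
\end{abstract}

\maketitle

\section*{Introduction}

How much structure does it take to write down a homotopy type?
For spaces there are three classical answers, each more economical than the one before.
Small categories suffice, by work of Quillen and Thomason \cite{thomason:cat}.
For connected spaces, McDuff showed that monoids suffice \cite{mcduff}.
And by the theorem of Kan and Thurston \cite{kan-thurston}, groups suffice
if one is willing to apply a plus construction.
Schwede \cite{schwede:cat} extended the first answer to the orbispaces of Gepner and
Henriques \cite{gepner-henriques}: every orbispace is the global nerve of a small category,
and that category can be taken to come from a complex of finite groups.

The usual picture of an orbispace is simpler than this: it is a space divided by one finite group,
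with the stabilizers remembered. Taken literally, the picture is wrong.
A 2-sphere with a single cone point is simply connected as an orbifold,
so it is not homotopy equivalent to a quotient by any discrete group.
The strongest positive result so far enlarges the class of groups.
Pardon \cite{pardon:enough} proved that every compact orbifold is a quotient by a compact Lie group,
following partial results of L{\"u}ck and Oliver \cite{lueck-oliver}
and of Henriques and Metzler \cite{henriques-metzler}.

In this paper we keep the finite groups, and we prove that the picture is correct up to
plus construction. An orbispace $X$ has a space $X(K)$ of `$K$-fixed points' for
every finite group $K$. We call a morphism {\em acyclic} if, for all $K$, the homotopy fibers of the map
on $K$-fixed points have the integral homology of a point.
Such a morphism is an isomorphism in every homology or cohomology theory, twisted or not.
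This includes the theories that see isotropy, such as equivariant $K$-theory and cobordism.
Theorem \ref{thm:finite} says that every finite complex of finite groups $X$
with injective transition homomorphisms, for example every compact orbifold,
receives an acyclic morphism
\[ M\dq G\ \to\ X \]
from the quotient of a finite complex $M$ by a finite group $G$.
The dimension of $M$ is at most that of $X$.
One symmetric group $G$ works for all $X$ of bounded dimension and bounded isotropy, compact or not.
So every orbifold of this kind has the homology of a finite group action.
Pardon's theorem follows in a few lines, because unitary groups are connected;
see Corollary \ref{cor:structures} and Example \ref{eg:pardon}.

There is also a version for manifolds.
Theorem \ref{thm:cobordism} shows that every closed orbifold is cobordant to the quotient of a
closed manifold by a finite group. It also shows that such a quotient bounds an orbifold precisely when
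the action bounds after induction to a larger finite group. Together these give an isomorphism
\[ \colim_G\, \Omega^G_*\ \cong\ \Omega_*^{\mathrm{orb}} \]
for unoriented, oriented and complex cobordism.
Orbifold cobordism, as studied in \cite{angel, druschel, pardon:bordism},
is thereby reduced to the equivariant cobordism of Conner and Floyd \cite{conner-floyd}.

All of this comes from a single group. Hall \cite{hall} constructed a countable, locally finite group
$\mU$ into which every finite group embeds, uniquely up to conjugation.
We show that the centralizers of its finite subgroups are acyclic.
This makes $\mU$ a discrete counterpart of the universal compact Lie group of \cite{schwede:orbispace}:
by Theorem \ref{thm:universal}, proper $\mU$-spaces model orbispaces and representable morphisms
up to homology. An unexpected consequence is Theorem \ref{thm:three}.
The universal orbispace, to which every orbifold has an essentially unique representable morphism,
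can be built from cells of dimension at most three.

Our results concern the orbispaces that are glued along {\em injective} homomorphisms.
These include all orbifolds, but not all the orbispaces considered in \cite{schwede:cat}.
Also, the complex $M$ of Theorem \ref{thm:finite} is in general not a manifold.
Section \ref{sec:hall} contains the group theory and
Section \ref{sec:orbispaces} the homotopy theory;
we turn to orbifolds in Section \ref{sec:orbifolds}.

\section{Centralizers in Hall's universal group}
\label{sec:hall}

The goal of this section is Theorem \ref{thm:centralizer}, the acyclicity of centralizers in $\mU$.
Proposition \ref{prop:finite filling} then replaces these infinite groups by finite acyclic complexes.

\bigskip

We start by recalling where the methods come from.
Two free actions of a finite group on the same finite set are conjugate.
This observation underlies Hall's construction, and it was used by
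Leary and Stancu \cite{leary-stancu} in their work on realizing fusion systems.
Proving acyclicity by absorbing a subgroup into a commuting copy of itself goes back to
Mather \cite{mather} and to Baumslag, Dyer and Heller \cite{BDH}.
Berrick \cite{berrick} axiomatized the argument in his notion of a {\em binate} group,
and he showed that $\mU$ itself is acyclic.
The first half of the proof of Theorem \ref{thm:centralizer} is this argument,
carried out relative to a finite subgroup.
The use of perfect subgroups to obtain finite complexes
is modeled on work of Hausmann and Vogel \cite{hausmann-vogel}.

A space is {\em acyclic} if it has the integral homology of a point, and a group is acyclic if
its classifying space is. A map is acyclic if all its homotopy fibers are.
A space is {\em hypoabelian} if none of its fundamental groups has a non-trivial perfect subgroup.
We use two standard facts, see \cite{hausmann-husemoller, raptis}.
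\begin{itemize}
\item[(A1)] A map is acyclic if and only if it induces an isomorphism on homology
  for every local coefficient system on the target.
  Hence a homotopy colimit of acyclic maps is acyclic.
\item[(A2)] If $Y\to Y'$ is acyclic and $Z$ is hypoabelian,
  then $\map(Y',Z)\to\map(Y,Z)$ is a weak equivalence.
\end{itemize}

\begin{con}[Hall's group]\label{con:hall}
We set $G_1=\Sigma_3$, and we let $G_{j+1}$ be the group of all permutations of the set $G_j$.
Left translation embeds $G_j$ into $G_{j+1}$, and $\mU$ is the union of these finite groups.
It has the following properties.
\begin{itemize}
\item[(H1)] Every finite group embeds into $\mU$.
\item[(H2)] Any two embeddings of a finite group $K$ into $\mU$ are conjugate.
\item[(H3)] If $H$ is a subgroup of a finite group $L$,
  then every embedding of $H$ into $\mU$ extends to an embedding of $L$.
\end{itemize}
Property (H1) holds because the $G_j$ are symmetric groups of unbounded degree.
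Two embeddings of $K$ into $G_j$ give two free $K$-actions on the set $G_j$.
These actions are isomorphic, so the embeddings are conjugate in $G_{j+1}$; this is (H2).
For (H3), one embeds $L$ by (H1) and corrects the restriction to $H$ by (H2).
\end{con}

\begin{thm}\label{thm:centralizer}
Let $K$ be a finite subgroup of $\mU$, with centralizer $C$.
Then $C$ is acyclic, and it is the union of an increasing sequence of finite perfect subgroups.
\end{thm}
\begin{proof}
We first let $A$ be any finite subgroup of $C$, and we construct a commuting copy of it.
The subgroup $H$ generated by $K$ and $A$ is finite.
By (H3), its inclusion extends to an embedding of $H\times A$ into $\mU$.
We write $\varphi:A\to \mU$ for the restriction to the second factor.
The image of $\varphi$ commutes with $H$, so it lies in $C$.
The two maps
\[ K\times A\ \to\ \mU\ ,\qquad (k,a)\longmapsto k\,\varphi(a)
\text{\quad and\quad} (k,a)\longmapsto k\, a\,\varphi(a) \]
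are homomorphisms. Both are injective, because the second coordinate in $H\times A$ determines $a$.
By (H2), some $u\in\mU$ conjugates the first into the second.
Setting $a=1$ shows that $u\in C$, and setting $k=1$ gives
\begin{equation}\label{eq:binate}
 u\,\varphi(a)\,u^{-1}\ =\ a\,\varphi(a) \text{\qquad for all $a\in A$.}
\end{equation}

To prove acyclicity, it suffices to show that $H_n(C)=0$ for all $n\geq 1$,
where homology is taken with coefficients in an arbitrary field. We argue by induction on $n$.
Any given class in $H_n(C)$ comes from a class $y\in H_n(A_0)$ for a finite subgroup $A_0$ of $C$.
The vector spaces $H_i(A_0)$ are finite-dimensional, and homology commutes with directed unions.
So the inductive hypothesis provides a finite subgroup $A$ of $C$ that contains $A_0$
and such that $H_i(A_0)\to H_i(A)$ is zero for $0<i<n$.
We let $x\in H_n(A)$ be the image of $y$.
By naturality of the K{\"u}nneth isomorphism, the diagonal $\Delta:A\to A\times A$ satisfies
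\[ \Delta_*(x)\ =\ x\times 1\ +\ 1\times x\ . \]
Now we choose $\varphi$ for this group $A$, and we consider the homomorphism
$\mu:A\times A\to C$ given by $\mu(a,b)=a\,\varphi(b)$.
By \eqref{eq:binate}, the homomorphisms $\varphi$ and $\mu\circ\Delta$ are conjugate in $C$.
Writing $\iota:A\to C$ for the inclusion, we obtain
\[ \varphi_*(x)\ =\ \mu_*(\Delta_*(x))\ =\ \iota_*(x)+\varphi_*(x)\ . \]
So the given class $\iota_*(x)$ is zero.

For the second claim we take $j$ so large that $K\subset G_j$ and $m=|G_j|/|K|$ is at least 5.
The group $W_j=C\cap G_{j+1}$ is the automorphism group of the free $K$-set $G_j$,
so it is isomorphic to the wreath product $K\wr\Sigma_m$.
The quotient of this wreath product by the normal closure of the alternating group $A_m$ is abelian.
Indeed, in the quotient the $m$ commuting copies of $K$ are identified with each other,
and a transposition commutes with any copy that it does not move.
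So the commutator subgroup $P_j$ of $W_j$ is generated by conjugates of the perfect group $A_m$,
and hence $P_j$ is perfect.
The union of the groups $P_j$ is the commutator subgroup of $C$.
This is all of $C$, because $C$ is acyclic.
\end{proof}

\begin{prop}\label{prop:finite filling}
Let $C$ be the centralizer of a finite subgroup of $\mU$, and let $n\geq 0$.
Every map $f:Y\to BC$ from a finite CW-complex of dimension less than $n$
extends over a finite acyclic CW-complex $T\supset Y$ of dimension at most $n$.
\end{prop}
\begin{proof}
For $n\leq 1$ we can take $T$ to be the cone on $Y$. So we assume that $n\geq 2$.

We write $C$ as an increasing union of finite perfect groups $P_j$.
We let $A_j$ be the homotopy fiber of the plus construction $BP_j\to BP_j^+$;
this is an acyclic space, compare \cite{dror}.
The homotopy colimit of the spaces $BP_j^+$ is simply connected and has the homology of $BC$,
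so it is contractible. Hence the map from the homotopy colimit of the spaces $A_j$ to $BC$ is
an equivalence. Since $Y$ is finite, $f$ factors up to homotopy through $A=A_j$ for some $j$.

The space $BP_j^+$ is simply connected with finite reduced homology groups,
so its homotopy groups are finite. Hence $A$ is a connected space with finite homotopy groups,
and so it is equivalent to a CW-complex with finite skeleta \cite{wall}.
After passing to a mapping cylinder we may assume that $A$ is such a CW-complex
and that it contains $Y$ as a subcomplex.

The $(n-1)$-skeleton $B$ of $A$ is finite and contains $Y$.
Its only possibly non-trivial reduced homology group is $H_{n-1}(B;\mZ)$, which is free of finite rank.
Since $A$ is acyclic, the boundary map $H_n(A,B;\mZ)\to H_{n-1}(B;\mZ)$ is surjective.
The group $H_n(A,B;\mZ)$ is generated by the $n$-cells,
so the Hurewicz map $\pi_n(A,B)\to H_n(A,B;\mZ)$ is surjective too.
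We can thus represent a basis of $H_{n-1}(B;\mZ)$ by maps $S^{n-1}\to B$ that are null-homotopic in $A$.
Attaching $n$-cells to $B$ along these maps yields a finite acyclic complex $T$,
and the null-homotopies extend the inclusion of $B$ to a map $T\to A$.
The composite $T\to A\to BC$ extends $f$ up to homotopy,
and hence strictly by the homotopy extension property.
\end{proof}

\section{Orbispaces versus group actions}
\label{sec:orbispaces}

In this section we compare orbispaces with actions of discrete groups.
We treat Hall's group first, in Theorems \ref{thm:universal} and \ref{thm:three}.
The main result, Theorem \ref{thm:finite}, then descends from $\mU$ to one of its finite subgroups.

\medskip

From now on we work in the language of $\infty$-categories \cite{lurie}.
Presheaves take values in spaces, and all limits and colimits are homotopy limits and colimits.

The global orbit category $\Ogl$ has the finite groups as objects.
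Its space of morphisms from $K$ to $G$ is the nerve of the groupoid of homomorphisms $K\to G$
and conjugations by elements of $G$.
The orbispaces of \cite{schwede:cat} are the presheaves on $\Ogl$.
We let $\Oinj$ be the subcategory with the same objects that consists of the components of the
injective homomorphisms.

\begin{defn}
A {\em faithful orbispace} is a presheaf on $\Oinj$.
A morphism $X\to Y$ of faithful orbispaces is {\em acyclic}
if the map $X(K)\to Y(K)$ is acyclic for every finite group $K$.
It is a {\em homology equivalence} if all these maps induce isomorphisms on integral homology.
\end{defn}

This variant of orbispaces is also due to Gepner and Henriques \cite{gepner-henriques}.
Its morphisms correspond to the representable morphisms of stacks,
i.e., to those that are injective on isotropy groups.

\begin{rem}\label{rk:kan extension}
Left Kan extension along $\Oinj\to\Ogl$ turns a faithful orbispace $X$ into an
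orbispace in the sense of \cite{schwede:cat}. Its value at $K$ is
\[ {\coprod}_{N\triangleleft K}\ X(K/N)\ . \]
For representable $X$, this is the decomposition of the set of homomorphisms by their kernels;
the general case follows because both sides preserve colimits.
So the acyclic morphisms that we construct below remain acyclic at every finite group
after extension to $\Ogl$.
The terminal faithful orbispace extends to the functor that sends $K$ to its set of normal subgroups.
This is Rezk's normal subgroup classifier \cite{rezk}.
\end{rem}

\begin{con}[Global quotients]\label{con:quotient}
Let $G$ be a discrete group. We define a faithful orbispace $\bB G$ by letting
$\bB G(K)$ be the nerve of the groupoid of injective homomorphisms $K\to G$ and conjugations.
Thus
\begin{equation}\label{eq:BG(K)}
 \bB G(K)\ \simeq\ {\coprod}_{[\alpha:K\hookrightarrow G]}\ B C_G(\alpha(K))\ ,
\end{equation}
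where the union runs over conjugacy classes, and $C_G$ denotes the centralizer.
If $G$ is finite, then $\bB G$ is the presheaf represented by $G$.

Let $\alpha:K\to G$ and $\beta:L\to G$ be embeddings of finite groups.
The homotopy fiber of $\beta_*:\bB L(K)\to\bB G(K)$ over $\alpha$
is the set of $G$-maps from $G/\alpha(K)$ to $G/\beta(L)$.
So the category of elements of $\bB G$ is equivalent to the category of $G$-orbits with finite isotropy.
By Elmendorf's theorem \cite{elmendorf}, faithful orbispaces over $\bB G$ are therefore equivalent to
{\em proper} $G$-CW-complexes, i.e., those with finite isotropy groups; compare \cite{rezk}.
We write $M\dq G$ for the faithful orbispace that corresponds to $M$.
The functor $M\mapsto M\dq G$ preserves colimits, and it takes $G/K$ to $\bB K$.
\end{con}

The next proposition makes precise that acyclic morphisms are invisible to homology.
Functors as in part (i) with values in spectra, or in the opposite category of spectra, are the
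twisted homology and cohomology theories over $X$.

\begin{prop}\label{prop:invisible}
Let $f:X'\to X$ be an acyclic morphism of faithful orbispaces.
\begin{enumerate}[\em (i)]
\item Let $h$ be a colimit preserving functor from faithful orbispaces over $X$
  to a cocomplete stable $\infty$-category. Then $h(X')\to h(X)$ is an equivalence.
\item Let $B$ be a faithful orbispace all of whose values are hypoabelian.
  Then $f^*:\map(X,B)\to\map(X',B)$ is an equivalence.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Objects over $X$ are presheaves on the category of elements of $X$.
The presheaf that corresponds to $X'$ takes an element $c:\bB K\to X$ to the fiber $X'_c$ of
$X'(K)\to X(K)$ over $c$. Since $h$ preserves colimits, $h(X')$ is the coend of the objects
$X'_c\otimes h(d)$, for elements $c$ and $d$. The same holds for $h(X)$, with all fibers contractible.
For an acyclic space $A$, the map $\Sigma^\infty_+A\to\Sigma^\infty_+\ast$ is an equivalence.
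So $A\otimes E\to E$ is an equivalence for every object $E$ of a cocomplete stable $\infty$-category,
and the two coends agree.

(ii) The space $\map(X,B)$ is the end of the spaces $\map(X(K),B(L))$.
So the claim follows from (A2).
\end{proof}

\begin{thm}\label{thm:universal}
\begin{enumerate}[\em (i)]
\item The morphism from $\bB\mU$ to the terminal faithful orbispace is acyclic.
\item Every faithful orbispace $X$ receives a natural acyclic morphism $M\dq \mU\to X$,
  where $M$ is a proper $\mU$-CW-complex.
\item The functor $M\mapsto M\dq\mU$ from proper $\mU$-CW-complexes to faithful orbispaces becomes
  an equivalence of $\infty$-categories after inverting the homology equivalences in the target
  and their preimages in the source.
\end{enumerate}
\end{thm}
\begin{proof}
By (H1) and (H2), the union \eqref{eq:BG(K)} for $G=\mU$ has exactly one summand.
That summand is acyclic by Theorem \ref{thm:centralizer}, which proves (i).
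So the projection $X\times\bB\mU\to X$ is acyclic for every $X$.
Its source is an object over $\bB\mU$, so Construction \ref{con:quotient} gives (ii).

For (iii) we identify the functor in question with the forgetful functor $L$ from objects over $\bB\mU$.
Its right adjoint is $R(X)=X\times\bB\mU$, and the adjunction counit is the acyclic projection.
By the 2-out-of-3 property, $LR$ preserves homology equivalences.
So $L$ and $R$ both descend to the localizations.
The image under $L$ of the adjunction unit is a section of a counit, and hence a homology equivalence.
Thus unit and counit both become invertible.
\end{proof}

\begin{cor}\label{cor:filtered}
For every functor $h$ from $\Oinj$ to spectra, the canonical map
\[ \colim_j\, \pi_*(h(G_j))\ \to\ \pi_*\left(\colim_{\Oinj} h\right) \]
is an isomorphism. For every contravariant functor from $\Oinj$ to abelian groups,
the higher limits $\lim^n_{\Oinj}$ vanish for $n\geq 2$.
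\end{cor}
\begin{proof}
We extend $h$ to a colimit preserving functor on faithful orbispaces.
Its value at the terminal object is the colimit of $h$.
Since $\bB\mU$ is the sequential colimit of the representables $\bB G_j$,
the first claim follows from Theorem \ref{thm:universal} (i) and Proposition \ref{prop:invisible} (i).
The same argument applies to a functor with values in the opposite of the derived category of $\mZ$.
It identifies the higher limits over $\Oinj$ with those over the tower of groups $G_j$,
and these vanish above degree one.
\end{proof}

We say that a faithful orbispace has {\em dimension at most $d$} if it can be built
by attaching cells $\bB K\times D^i$ along $\bB K\times S^{i-1}$, with $K$ finite and $i\leq d$.
The terminal faithful orbispace has every finite group among its isotropy groups.
Nevertheless it is very small.

\begin{thm}\label{thm:three}
The terminal faithful orbispace has dimension at most three.
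\end{thm}
\begin{proof}
We perform Quillen's plus construction on $X_1=\bB\mU$.
As the mapping telescope of the $\bB G_j$, this orbispace has dimension at most one.
For a faithful orbispace $X$, we write $C(X)$ and $\tilde C(X)$ for the presheaves of integral chains
and of reduced chains, considered as objects of the derived $\infty$-category.
Then $C(\bB K)$ corepresents evaluation at $K$,
and $\tilde C(X_1)\simeq 0$ by Theorem \ref{thm:universal} (i).

For every finite group $K$, up to isomorphism, and every element of $\pi_1(X_1(K))$,
we attach a cell $\bB K\times D^2$ along the corresponding morphism $\bB K\times S^1\to X_1$.
We call the result $X_2$, and we write $(K_s)_{s\in S}$ for the family of groups of these cells.
Every pair $(X_2(K),X_1(K))$ is 1-connected, and every loop in $X_1(K)$ dies in $X_2(K)$.
So all values of $X_2$ are simply connected. Since $\tilde C(X_1)\simeq 0$, the cell structure
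gives an equivalence
\begin{equation}\label{eq:free chains}
 {\bigoplus}_{s\in S}\, C(\bB K_s)[2]\ \xrightarrow{\ \simeq\ }\ \tilde C(X_2)\ .
\end{equation}
The restriction of \eqref{eq:free chains} to the summand $s$ is classified by an element of
$H_2(X_2(K_s);\mZ)$. By the Hurewicz theorem, this element is represented by a map $S^2\to X_2(K_s)$,
or equivalently by a morphism $\bB K_s\times S^2\to X_2$.
We attach cells $\bB K_s\times D^3$ along all these morphisms and call the result $X_3$.
Then $\tilde C(X_3)$ is the cofiber of \eqref{eq:free chains}, and hence zero.
So all values of $X_3$ are simply connected and acyclic, and $X_3$ is a terminal object.
\end{proof}

Now we replace $\mU$ by a finite group. The orbispaces to which this applies are best described
as complexes of groups.

\begin{defn}\label{def:complex}
A {\em complex of finite groups} over a poset $P$ is a functor $\Gc:P\to\Oinj$.
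Its {\em realization} is the faithful orbispace
\[ |\Gc|\ =\ \colim_{x\in P}\, \bB\Gc(x)\ . \]
The {\em height} of $P$ is the supremum of the lengths $n$ of chains $x_0<\dots<x_n$ in $P$.
\end{defn}

Such a functor consists of finite groups $\Gc(x)$, injective homomorphisms $\Gc(x)\to\Gc(y)$ for $x\leq y$,
and twisting elements that make these homomorphisms compatible up to coherent conjugation.
This is Haefliger's notion \cite{haefliger}.
It agrees with the one in \cite[Sec.\,3]{schwede:cat}, except that the homomorphisms are
not required to be injective there.

\begin{thm}\label{thm:finite}
For all $d\geq 0$ and $m\geq 1$ there is a finite symmetric group $G$ with the following property.
Let $\Gc$ be a complex of groups of order at most $m$ over a poset $P$ of height at most $d$.
Then there are a $G$-CW-complex $M$ of dimension at most $d$ and an acyclic morphism
\[ M\dq G\ \to\ |\Gc|\ . \]
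If $P$ is finite, then $M$ can be taken to be finite.
\end{thm}
\begin{proof}
We begin by choosing the group. For a finite group $K$, the space $\bB G_j(K)$ is the nerve of a
finite groupoid, so it has finite skeleta. The colimit of these spaces over $j$ is $\bB\mU(K)$,
the classifying space of the centralizer of an embedded copy of $K$.
We set $j(-1)=1$ and choose numbers $j(0)\leq\dots\leq j(d)$ inductively.
Given $j(n-1)$, we apply Proposition \ref{prop:finite filling} to the map from the $(n-1)$-skeleton
of $\bB G_{j(n-1)}(K)$ to $\bB\mU(K)$.
This gives a finite acyclic complex $T_{K,n}$ of dimension at most $n$.
By finiteness of $T_{K,n}$, there is a commutative square of spaces
\begin{equation}\label{eq:square}\begin{aligned}
\xymatrix{ \sk_{n-1}\bB G_{j(n-1)}(K)\ar[r]\ar[d] & T_{K,n}\ar[d]\\
 \bB G_{j(n-1)}(K)\ar[r] & \bB G_{j(n)}(K) }
\end{aligned}\end{equation}
provided that $j(n)$ is large enough.
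There are only finitely many groups $K$ of order at most $m$ up to isomorphism,
so we can choose $j(n)$ to work for all of them. We set $G=G_{j(d)}$.

Now we let $\Gc:P\to\Oinj$ be given. We write $E_n$ for the presheaf on $P$ with values
\[ E_n(x)\ =\ \bB G_{j(n)}(\Gc(x))\ . \]
The {\em depth} of $x\in P$ is the maximal length of a chain in $P$ with smallest element $x$.
We construct presheaves $T_n$ on $P$ and morphisms $T_n\to E_n$, for $-1\leq n\leq d$, such that:
\begin{enumerate}[(a)]
\item the presheaf $T_n$ is built from cells $P(-,x)\times D^i$ with $i\leq n$,
  and the number of cells is finite if $P$ is finite;
\item the space $T_n(x)$ is acyclic whenever $x$ has depth at most $n$.
\end{enumerate}
We start with the empty presheaf $T_{-1}$.
Suppose that $T_{n-1}$ has been constructed, and let $x$ have depth $n$.
By (a), the space $T_{n-1}(x)$ is equivalent to a CW-complex of dimension less than $n$.
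So its map to $E_{n-1}(x)$ lifts to the $(n-1)$-skeleton.
The square \eqref{eq:square} then factors the composite $T_{n-1}(x)\to E_n(x)$ as
\begin{equation}\label{eq:factor}
 T_{n-1}(x)\ \to\ T_{\Gc(x),n}\ \to\ E_n(x)\ .
\end{equation}
We define $T_n$ as a pushout
\[ \xymatrix{ \coprod_x P(-,x)\times T_{n-1}(x)\ar[r]\ar[d] & \coprod_x P(-,x)\times T_{\Gc(x),n}\ar[d]\\
 T_{n-1}\ar[r] & T_n } \]
where $x$ runs over the elements of depth $n$.
By the Yoneda lemma, the factorizations \eqref{eq:factor} extend
$T_{n-1}\to E_n$ to a morphism $T_n\to E_n$.
The mapping cylinder of the first map in \eqref{eq:factor} is obtained from $T_{n-1}(x)$ by attaching
cells of dimension at most $n$, and finitely many cells suffice if $T_{n-1}(x)$ is finite.
This gives (a). If $y<x$ and $x$ has depth $n$, then $y$ has depth greater than $n$.
So $T_n(y)=T_{n-1}(y)$ for $y$ of depth less than $n$, and $T_n(x)=T_{\Gc(x),n}$ for $x$ of depth $n$.
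This gives (b) and completes the construction. All values of $T=T_d$ are acyclic.

We let $F$ be the colimit preserving functor from presheaves on $P$ to faithful orbispaces that
sends $P(-,x)$ to $\bB\Gc(x)$. It takes the terminal presheaf to $|\Gc|$.
Its right adjoint sends $Y$ to the presheaf $x\mapsto Y(\Gc(x))$.
The morphism $T\to E_d$ is therefore adjoint to a morphism $F(T)\to\bB G$.
By Construction \ref{con:quotient}, this exhibits $F(T)$ as $M\dq G$ for a $G$-space $M$.
By (a), the orbispace $F(T)$ is built from cells $\bB\Gc(x)\times D^i$ with $i\leq d$.
As an object over $\bB G$, each such cell corresponds to a $G$-cell $G/H\times D^i$ with $H\cong\Gc(x)$.
So $M$ is equivalent to a $G$-CW-complex of dimension at most $d$, which is finite if $P$ is.

It remains to see that the morphism $F(T)\to F(\ast)=|\Gc|$ is acyclic.
The value of $F(T)$ at $K$ is the coend of the spaces $T(y)\times\bB\Gc(x)(K)$.
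So the map $F(T)(K)\to|\Gc|(K)$ is a colimit of projections
\[ T(y)\times\bB\Gc(x)(K)\ \to\ \bB\Gc(x)(K)\ . \]
These projections are acyclic, and hence so is their colimit by (A1).
\end{proof}

\begin{eg}[Teardrops]
The 2-sphere with one cone point of order $p\geq 2$ is the pushout $X$ of
$\bB\mZ/p\longleftarrow S^1\to D^2$, where the left morphism is a generator of the fundamental group.
The space $X(1)$ is simply connected. So $X$ admits no morphism to $\bB G$ for any discrete group $G$,
because the group $\mZ/p$ would have to inject into $G$.

For $p\in\{2,3,5\}$, an acyclic morphism as in Theorem \ref{thm:finite} is easy to write down.
We let $T$ be the 2-complex of the presentation $\langle a,b\mid (ab)^2=a^3=b^5\rangle$.
It is acyclic, and its fundamental group maps onto $A_5$.
We choose a loop in $T$ whose image in $A_5$ has order $p$,
and we use it to replace the disc $D^2$ by $T$.
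The new pushout has an acyclic morphism to $X$.
It also has a morphism to $\bB A_5$, so it is of the form $M\dq A_5$.

No solvable group can be used here. Indeed, if $M\dq G\to X$ is acyclic,
then the fundamental group of $(M\dq G)(1)$ is perfect, and its image in $G$ contains $\mZ/p$.
\end{eg}

\begin{rem}[The Kan--Thurston theorem for orbispaces]
Leary's equivariant Kan--Thurston theorem \cite{leary} replaces a finite $G$-complex $M$ by a
finite, locally CAT(0) cube complex with $G$-action, without changing the homology of the fixed point sets.
This applies to quotients of group actions, and Theorem \ref{thm:finite} extends its reach
to complexes of groups that need not be developable.
So if $P$ is finite and connected, there is a homology equivalence $\bB\Gamma\to|\Gc|$,
where $\Gamma$ is a virtually torsion-free group that acts properly and cocompactly
on a CAT(0) cube complex.
\end{rem}

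\section{Orbifolds, vector bundles, and cobordism}
\label{sec:orbifolds}

In this section we apply the previous results to orbifolds.
We first explain how structures on one finite group propagate to all orbifolds of bounded size,
and then we compare orbifold cobordism with equivariant cobordism.

\medskip

Our orbifolds are smooth. We regard them as stacks, so they need not be effective.
For a manifold $N$ with an action of a finite group $G$, the symbol $N\dq G$ denotes the quotient stack.
An orbifold of dimension $d$ has a triangulation in which the isotropy is constant on open simplices,
and in which the open star of a simplex retracts onto the classifying stack of its isotropy group.
The isotropy groups form a complex of finite groups over the poset of simplices,
see \cite{haefliger, moerdijk-pronk}.
This poset has height $d$, and the realization is the orbispace of the orbifold.
So Theorem \ref{thm:finite} applies to all orbifolds with isotropy groups of bounded order,
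and it provides a finite complex $M$ for every compact orbifold.

\begin{cor}\label{cor:structures}
Let $G$ be the finite group of Theorem \ref{thm:finite} for the bounds $d$ and $m$.
Let $B$ be a faithful orbispace with hypoabelian values such that $B(G)$ is non-empty.
Then there is a morphism $|\Gc|\to B$ for every complex $\Gc$ of groups of order at most $m$
over a poset of height at most $d$.
\end{cor}
\begin{proof}
A point of $B(G)$ gives a morphism $M\dq G\to\bB G\to B$.
By Proposition \ref{prop:invisible} (ii), it factors through the acyclic morphism $M\dq G\to|\Gc|$.
\end{proof}

\begin{eg}[Vector bundles]\label{eg:pardon}
We let $B(K)$ be the classifying space of the topological groupoid of those unitary $K$-representations
of dimension $|G|$ that are multiples of the regular representation.
This condition is preserved by restriction to subgroups, so $B$ is a faithful orbispace.
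The automorphism group of a representation is a product of unitary groups,
so every value of $B$ is empty or simply connected.
The regular representation of $G$ is a point of $B(G)$.
Corollary \ref{cor:structures} thus shows that $|\Gc|$ carries a vector bundle of rank $|G|$
all of whose fibers are multiples of the regular representation.
For an orbifold, the frame bundle of this vector bundle is a manifold,
so the orbifold is a quotient by a unitary group.

This is the main theorem of \cite{pardon:enough}, where it is proved by obstruction theory
and the Chern character. The present argument shows in addition that the bundle can be chosen to become
flat, with finite holonomy, on the source of an acyclic morphism.
\end{eg}

\begin{eg}[A Cayley theorem]
We can also take $B(K)=\bB G(K)^+$, the plus construction with respect to the maximal perfect
subgroups of the fundamental groups.
Then Corollary \ref{cor:structures} says that $|\Gc|$ has a representable morphism
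to the plus construction of the classifying orbispace of a finite symmetric group.
For $p$-local finite groups, a $p$-complete statement of this kind is due to
Castellana and Libman \cite{castellana-libman}.
\end{eg}

We come to cobordism. We fix one of the following flavors of orbifolds:
unoriented, oriented, or stably almost complex,
where the last means a complex structure on the sum of the tangent bundle and a trivial bundle.
We may also require all orbifolds to be effective.
We write $\Omega^{\mathrm{orb}}_n$ for the cobordism group of closed $n$-dimensional orbifolds
of the chosen flavor. For a finite group $G$, we write $\Omega^G_n$ for the cobordism group of
closed $G$-manifolds $N$ such that $N\dq G$ has this flavor.
If $G$ is a subgroup of $G'$, then $(G'\times_G N)\dq G'=N\dq G$.
So the quotient maps $\Omega^G_n\to\Omega^{\mathrm{orb}}_n$ are compatible with induction.

\begin{thm}\label{thm:cobordism}
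\begin{enumerate}[\em (i)]
\item Every closed orbifold $X$ is cobordant to $N\dq G$ for a closed manifold $N$ with an action of a
  finite group $G$. The cobordism can be chosen to have a representable retraction onto $X$.
\item Let $G$ be a finite group and $N$ a closed $G$-manifold. Then $N\dq G$ bounds a compact orbifold
  if and only if there is a finite group $G'$ containing $G$ such that
  $G'\times_G N$ bounds a compact $G'$-manifold.
\end{enumerate}
Hence the quotient maps define an isomorphism
$\colim_j\Omega_n^{G_j}\cong\Omega_n^{\mathrm{orb}}$.
\end{thm}

For the proof we introduce two homology theories on orbifolds.

\begin{con}
A {\em uniformization} of a compact orbifold $Y$, possibly with boundary,
is a principal $\mU$-bundle over $Y$ whose total space is a manifold, i.e., has trivial isotropy groups.
The orbifold $Y$ has finitely many components, and their fundamental groups are finitely generated.
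Since $\mU$ is locally finite, every uniformization is induced from a principal $G_j$-bundle $N\to Y$
for some $j$. Then $N$ is a compact $G_j$-manifold with $Y=N\dq G_j$.
Similarly, every isomorphism between two such induced bundles is defined over some larger $G_{j'}$.
So the cobordism group of uniformized closed orbifolds is $\colim_j\Omega_n^{G_j}$.

Now we let $W$ be any orbifold without boundary.
We write $\Omega_n(W)$ for the group of cobordism classes of pairs $(Y,f)$,
where $Y$ is a closed $n$-dimensional orbifold of the chosen flavor and $f:Y\to W$ is a
smooth representable map. We define $\Omega_n^\sharp(W)$ in the same way,
but with uniformizations on all orbifolds $Y$ and on all cobordisms.

Both theories have Mayer--Vietoris sequences for open covers $W=W_1\cup W_2$.
To define the boundary of $(Y,f)$, we choose a smooth function on $Y$ that is negative outside of
$f^{-1}(W_1)$ and positive outside of $f^{-1}(W_2)$.
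By Sard's theorem, applied in finitely many charts, we may assume that 0 is a regular value.
The zero set is then a closed suborbifold with a product neighborhood, and it maps to $W_1\cap W_2$.
It inherits the flavor and, if there is one, the uniformization.
Exactness follows by the same cutting and pasting along such hypersurfaces as for manifolds,
see \cite{conner-floyd}. Forgetting the uniformization is a map of Mayer--Vietoris sequences.
\end{con}

\begin{prop}\label{prop:forget}
For every closed orbifold $W$, the forgetful map $\Omega^\sharp_*(W)\to\Omega_*(W)$ is an isomorphism.
\end{prop}
\begin{proof}
We first prove the analogous statement for an orbifold $V\dq K$,
where $K$ is a finite group and $V$ is a $K$-manifold without boundary.
A representable map $Y\to V\dq K$ is the same as a presentation $Y=N\dq K$, with $N$ a manifold,
together with a $K$-map $N\to V$. So
\[ \Omega_*(V\dq K)\ =\ \Omega_*^K(V)\ , \]
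where $\Omega_*^K(-)$ is the $K$-equivariant homology theory given by geometric bordism
of the chosen flavor.

A uniformization of $N\dq K$ is a $K$-equivariant principal $\mU$-bundle over $N$
on whose total space $K$ acts freely.
The $K$-equivariant principal $G_j$-bundles with this freeness property
are classified by the $K$-space $F_j=E\mathcal F_j/G_j$.
Here $\mathcal F_j$ is the family of subgroups of $K\times G_j$ that meet both factors trivially.
These subgroups are the graphs of injective homomorphisms from subgroups of $K$ to $G_j$.
For a subgroup $H$ of $K$, the fixed point space $F_j^H$ is the disjoint union of the classifying spaces
of the centralizers, over the conjugacy classes of injective homomorphisms $H\to G_j$,
see \cite{lashof-may}. In other words, $F_j^H\simeq\bB G_j(H)$.
We let $F$ be the mapping telescope of the $K$-spaces $F_j$.
Since uniformizations of compact orbifolds reduce to finite subgroups, we obtain
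\[ \Omega^\sharp_*(V\dq K)\ =\ \colim_j\Omega_*^K(V\times F_j)\ =\ \Omega_*^K(V\times F)\ , \]
and the forgetful map is induced by the projection $V\times F\to V$.

By Theorem \ref{thm:universal} (i), every fixed point space $F^H\simeq\bB\mU(H)$ is acyclic.
So all fixed point spaces of the unreduced suspension $SF$ are contractible,
and hence $SF$ is $K$-equivariantly contractible.
The mapping cone of $(V\times F)_+\to V_+$ is $V_+\wedge SF$, so it is equivariantly contractible too.
Hence the projection is an isomorphism in every $K$-homology theory, which proves the claim for $V\dq K$.

Now we cover $W$ by finitely many charts $W_i=V_i\dq K_i$.
We show by induction on $r$ that the forgetful map is an isomorphism for every open
subset $W'$ of $W_1\cup\dots\cup W_r$.
Every open subset of a chart is again a quotient of a manifold by a finite group,
so this holds for $r=1$. For the inductive step we cover $W'$ by its intersections with
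$W_1\cup\dots\cup W_{r-1}$ and with $W_r$.
The claim holds for both pieces and for their intersection.
So it holds for $W'$ by the Mayer--Vietoris sequences and the five lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cobordism}]
(i) By Proposition \ref{prop:forget}, the class of the identity map in $\Omega_n(X)$
lifts to $\Omega_n^\sharp(X)$. This says that $X$ is cobordant, through a cobordism
with a representable map to $X$ extending the identity, to an orbifold that admits a uniformization.
Such an orbifold is of the form $N\dq G_j$.

(ii) If $G'\times_G N$ bounds a compact $G'$-manifold, then the quotient of that manifold
has boundary $N\dq G$. Conversely, suppose that $Y=N\dq G$ is the boundary of a compact orbifold $Z$.
We embed $G$ into $\mU$, so that $\mU\times_G N$ is a uniformization of $Y$.
We let $W$ be the double of $Z$, a closed orbifold.
The inclusion of $Y$ into $W$ is representable, so it defines a class in $\Omega_n^\sharp(W)$.
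The image of this class in $\Omega_n(W)$ is zero, because $Z$ is a null-cobordism over $W$.
By Proposition \ref{prop:forget}, the class itself is zero.
So $Y$ bounds a compact orbifold to which its uniformization extends.
For large $j$, the extended uniformization and its identification over $Y$ reduce to the group $G_j$.
This exhibits $G_j\times_G N$ as the boundary of a compact $G_j$-manifold.

Parts (i) and (ii) are the surjectivity and the injectivity of the map
$\colim_j\Omega_n^{G_j}\to\Omega_n^{\mathrm{orb}}$.
\end{proof}

\begin{rem}
By part (i) of the theorem, two cobordism invariants of closed orbifolds agree as soon as they agree on
quotients of closed manifolds by finite groups.
In the oriented case, the retraction restricts to a representable map $N\dq G\to X$ of degree one.
We do not know which closed orbifolds $X$ admit a map of this kind that is also acyclic.
The teardrops do not. Indeed, the source of such a map would have a perfect fundamental group,
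so its underlying surface would be a sphere.
It would also have the same fixed point homology as the teardrop.
This forces it to be the same teardrop, which is not a global quotient.
\end{rem}

\begin{thebibliography}{99}

\bibitem{angel}
A.~{\'A}ngel, {\em A spectral sequence for orbifold cobordism.}
Banach Center Publ. 85 (2009), 141--154.

\bibitem{BDH}
G.~Baumslag, E.~Dyer, A.~Heller, {\em The topology of discrete groups.}
J. Pure Appl. Algebra 16 (1980), 1--47.

\bibitem{berrick}
A.\,J.~Berrick, {\em Universal groups, binate groups and acyclicity.}
Group theory (Singapore, 1987), de Gruyter, 1989, 253--266.

\bibitem{castellana-libman}
N.~Castellana, A.~Libman, {\em Wreath products and representations of $p$-local finite groups.}
Adv. Math. 221 (2009), 1302--1344.

\bibitem{conner-floyd}
P.\,E.~Conner, E.\,E.~Floyd, {\em Differentiable periodic maps.} Springer, 1964.

\bibitem{dror}
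E.~Dror, {\em Acyclic spaces.} Topology 11 (1972), 339--348.

\bibitem{druschel}
K.\,S.~Druschel, {\em Oriented orbifold cobordism.} Pacific J. Math. 164 (1994), 299--319.

\bibitem{elmendorf}
A.\,D.~Elmendorf, {\em Systems of fixed point sets.} Trans. Amer. Math. Soc. 277 (1983), 275--284.

\bibitem{gepner-henriques}
D.~Gepner, A.~Henriques, {\em Homotopy theory of orbispaces.} arXiv:math/0701916.

\bibitem{haefliger}
A.~Haefliger, {\em Complexes of groups and orbihedra.}
Group theory from a geometrical viewpoint (Trieste, 1990), World Scientific, 1991, 504--540.

\bibitem{hall}
P.~Hall, {\em Some constructions for locally finite groups.} J. London Math. Soc. 34 (1959), 305--319.

\bibitem{hausmann-husemoller}
J.-C.~Hausmann, D.~Husemoller, {\em Acyclic maps.} Enseign. Math. 25 (1979), 53--75.

\bibitem{hausmann-vogel}
J.-C.~Hausmann, P.~Vogel, {\em The plus construction and lifting maps from high dimensional manifolds.}
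Proc. Sympos. Pure Math. 32, Part 1 (1978), 67--76.

\bibitem{henriques-metzler}
A.~Henriques, D.\,S.~Metzler, {\em Presentations of noneffective orbifolds.}
Trans. Amer. Math. Soc. 356 (2004), 2481--2499.

\bibitem{kan-thurston}
D.\,M.~Kan, W.\,P.~Thurston, {\em Every connected space has the homology of a $K(\pi,1)$.}
Topology 15 (1976), 253--258.

\bibitem{lashof-may}
R.\,K.~Lashof, J.\,P.~May, {\em Generalized equivariant bundles.}
Bull. Soc. Math. Belg. S{\'e}r. A 38 (1986), 265--271.

\bibitem{leary}
I.\,J.~Leary, {\em A metric Kan--Thurston theorem.} J. Topol. 6 (2013), 251--284.

\bibitem{leary-stancu}
I.\,J.~Leary, R.~Stancu, {\em Realising fusion systems.} Algebra Number Theory 1 (2007), 17--34.

\bibitem{lueck-oliver}
W.~L{\"u}ck, B.~Oliver, {\em The completion theorem in $K$-theory for proper actions of a discrete group.}
Topology 40 (2001), 585--616.

\bibitem{lurie}
J.~Lurie, {\em Higher topos theory.} Annals of Mathematics Studies 170, Princeton University Press, 2009.

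\bibitem{mather}
J.\,N.~Mather, {\em The vanishing of the homology of certain groups of homeomorphisms.}
Topology 10 (1971), 297--298.

\bibitem{mcduff}
D.~McDuff, {\em On the classifying spaces of discrete monoids.} Topology 18 (1979), 313--320.

\bibitem{moerdijk-pronk}
I.~Moerdijk, D.\,A.~Pronk, {\em Simplicial cohomology of orbifolds.} Indag. Math. 10 (1999), 269--293.

\bibitem{pardon:enough}
J.~Pardon, {\em Enough vector bundles on orbispaces.} Compos. Math. 158 (2022), 2046--2081.

\bibitem{pardon:bordism}
J.~Pardon, {\em Orbifold bordism and duality for finite orbispectra.}
Geom. Topol. 27 (2023), 1747--1844.

\bibitem{raptis}
G.~Raptis, {\em Some characterizations of acyclic maps.}
J. Homotopy Relat. Struct. 14 (2019), 773--785.

\bibitem{rezk}
C.~Rezk, {\em Global homotopy theory and cohesion.} Preprint, 2014.

\bibitem{schwede:cat}
S.~Schwede, {\em Categories and orbispaces.} Algebr. Geom. Topol. 19 (2019), 3171--3215.

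\bibitem{schwede:orbispace}
S.~Schwede, {\em Orbispaces, orthogonal spaces, and the universal compact Lie group.}
Math. Z. 294 (2020), 71--107.

\bibitem{thomason:cat}
R.\,W.~Thomason, {\em Cat as a closed model category.}
Cahiers Topologie G{\'e}om. Diff{\'e}rentielle 21 (1980), 305--324.

\bibitem{wall}
C.\,T.\,C.~Wall, {\em Finiteness conditions for CW-complexes.} Ann. of Math. 81 (1965), 56--69.

\end{thebibliography}

\end{document}
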